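\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sh}{sh}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\title{A classification of positive Markov traces\\ on the infinite braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B_\infty$ be the infinite braid group. We show that its indecomposable positive Markov traces with parameter $z\ne0$ are exactly the Reshetikhin--Turaev invariants of unitary modular categories, modified by finitely many phases. Hence $1/|z|$ is a cyclotomic integer, and its possible values form a closed countable set. We also describe all indecomposable characters of $B_\infty$ whose asymptotic operator is injective. These include the characters of all unitary $R$-matrices. The proof carries the method of Olshanski and Okounkov over to braids and combines it with a finiteness theorem: once a compact symmetry group is removed, a finitely generated unitary braided tensor category has only finitely many simple objects up to invertible ones.
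\end{abstract}

\section{Introduction}

\paragraph{1.1. The infinite braid group.}
Let $\sigma_1,\dots,\sigma_{n-1}$ be the Artin generators of the braid group $B_n$, and let $B_\infty=\bigcup_nB_n$. We write $B_{(n)}$ for the subgroup generated by the $\sigma_i$ with $i>n$, and $\sh$ for the endomorphism $\sigma_i\mapsto\sigma_{i+1}$. For fixed $n$ put $u_i=\sigma_i\cdots\sigma_{n-1}$ and $u_n=1$. The braid relations give
\begin{equation}\label{coset}
u_i^{-1}u_j=u_j\,\sigma_{n-2}^{-1}\cdots\sigma_{i-1}^{-1}\in B_{n-1}\,\sigma_{n-1}\,B_{n-1}\qquad(j<i\le n).
\end{equation}
A \emph{character} is a central positive definite function $\varphi$ with $\varphi(1)=1$. It is a \emph{positive Markov trace with parameter $z$} if
\[
\varphi(b\sigma_n)=z\,\varphi(b)\qquad\text{for all }n\ge1,\ b\in B_n .
\]

\paragraph{1.2. The results.}
A positive Markov trace with $z\ne0$ yields a link invariant and a subfactor \cite{J,W1}. Such traces also describe particle statistics in low-dimensional quantum field theory \cite{FRS}. There $1/|z|$ is the statistical dimension, and its square is a Jones index \cite{L1}. We consider the problem of finding all these traces, and in particular all possible values of $|z|$.

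The answer is known under extra assumptions. For traces that factor through the symmetric group, $1/|z|$ is an integer \cite{T,DHR}. The traces that factor through Hecke or Birman--Murakami--Wenzl algebras were found by Ocneanu and Wenzl \cite{J,W1,W2}. The range $1/|z|<2$ is treated in \cite{FK}, and Longo and Rehren found gaps in the range $4<|z|^{-2}<6$ \cite{L2,R}. If only finitely many sectors are generated, then $1/|z|$ is a cyclotomic integer \cite{ENO}. Without such an assumption, we know of no earlier result that excludes any large value of $1/|z|$. Recall that the Jones index itself takes every value in $[4,\infty)$.

Theorem \ref{main} solves the problem with no assumption on relations, size or number of sectors. It follows from a description of characters (Theorem \ref{chars}) and a finiteness theorem for braided categories (Theorem \ref{finite}). The latter is a braided counterpart of the Doplicher--Roberts theorem \cite{DR}.

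Our starting point is the classification of characters of $\Gamma\wr\mathfrak S_\infty$ by Dudko and Nessonov \cite{DN}, which extends the method of Olshanski \cite{Ol} and Okounkov \cite{Ok}. They observed that Okounkov's asymptotic operators commute with the base group. The eigenvalues can therefore serve as labels, and each nonzero eigenvalue carries a finite-dimensional representation of $\Gamma$. Here the pure braids play the part of the base group, and Olshanski's diagrams become tangles. In \cite{Ok,DN} the multiplicities are shown to be integers by means of antisymmetrizers. These are not available for braids, and the main new step, Lemmas \ref{gap} and \ref{orbits}, takes their place.

Several other ingredients are borrowed. The algebras $\cM_n$ below were studied by Gohm and K\"ostler \cite{GK}, and $\cO_1$ corresponds to the statistics parameter of \cite{DHR,FRS}. The passage from a link invariant to a category follows Turaev and Wenzl \cite{TW}. Lemma \ref{amen} is the amenability theorem of Longo and Roberts \cite{LR}, of which we give a proof by averaging. We do not classify the characters whose asymptotic operator has a kernel, nor the modular categories themselves.

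\paragraph{1.3. The basic definitions.}
\begin{Def}
A \emph{unitary braided category} is a $C^*$-tensor category with simple unit $\one$, conjugates, finite direct sums, subobjects, and a unitary braiding $c_{X,Y}$.
\end{Def}

We use the following standard facts \cite{LR,M1,Tu}. Morphism spaces are finite-dimensional. A solution of the conjugate equations is \emph{standard} exactly when its left and right traces agree. Standard solutions define a positive trace $\Tr$, and the dimension is $d_X=\Tr(1_X)$. We write $\tr$ for the normalized trace and $XY$ for $X\otimes Y$. The partial trace of $c_{X,X}$ is a natural unitary $\theta_X$, the \emph{twist}. The \emph{monodromy} $m_{X,Y}=c_{Y,X}c_{X,Y}$ satisfies
\begin{equation}\label{balance}
\theta_{XY}=m_{X,Y}(\theta_X\otimes\theta_Y),\qquad
m_{X,YY'}=(m_{X,Y}\otimes1)\,U^*(1\otimes m_{X,Y'})\,U,
\end{equation}
where $U=c_{X,Y}\otimes1$. The function $S(X,Y)=\Tr(m_{X,Y})$ is symmetric and additive, and $S(\bar X,Y)=\overline{S(X,Y)}$. For simple $Y$, the map $X\mapsto S(X,Y)/d_Y$ is multiplicative.

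An object $Y$ is \emph{transparent} if $m_{X,Y}=1$ for all $X$. A transparent simple object has twist $\pm1$. An object $Y$ is \emph{invertible} if $Y\bar Y\cong\one$. A unitary braided category is \emph{modular} if it has finitely many simple objects and $\one$ is the only transparent one.

Let $(X_i)_{i\in I}$ be a family of objects. For a colouring $k\in I^n$ put $X_k=X_{k_1}\cdots X_{k_n}$. A braid $b\in B_n$ permutes the colourings and defines a unitary $X_k\to X_{bk}$. When $bk=k$, we denote the trace of this unitary by $\langle b,k\rangle_X$. It is the Reshetikhin--Turaev invariant of the coloured closure of $b$, with the blackboard framing.

A \emph{phase matrix} is a symmetric matrix $q=(q_{ij})$ with $|q_{ij}|=1$. We let $q(b,k)$ be the product over all crossings of $b$ of the numbers $q_{ij}^{\pm1}$, where $i,j$ are the colours at the crossing and $\pm$ is its sign. For numbers $(\alpha_i)$ we put $\alpha_k=\alpha_{k_1}\cdots\alpha_{k_n}$.

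\paragraph{1.4. Multiplicativity and the asymptotic operators.}
Let $\varphi$ be a character, $\cM$ the von Neumann algebra of its GNS representation, and $\tau$ the trace on $\cM$ that extends $\varphi$. We use the same letter for a braid and its image in $\cM$. The character is \emph{indecomposable} if $\cM$ is a factor. Put $\cM_n=\cM\cap B_{(n)}'$, and let $E_n$ be the $\tau$-preserving conditional expectation onto $\cM_n$. Note that $B_n\subset\cM_n$.

\begin{Prop}\label{mult}
The following are equivalent:
\begin{itemize}
\item[(a)] $\varphi$ is indecomposable;
\item[(b)] $\tau(xy)=\tau(x)\tau(y)$ for all $n$, all $x\in\cM_n$ and all $y\in B_{(n)}''$;
\item[(c)] $\varphi(xy)=\varphi(x)\varphi(y)$ for all $n$, all $x\in B_n$ and all $y\in B_{(n)}$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $T$ be the centre-valued trace and let $y\in B_{(n)}$. The braids $\sh^N(y)$ are conjugate to $y$ inside $B_{(n)}$, and their weak cluster points are central. Hence they converge weakly to $T(y)$, and $\tau(xy)=\tau(xT(y))$ for $x\in\cM_n$. This shows that (a) implies (b), which clearly implies (c). Under (c), for all braids $x,y$ we have $\tau(xT(y))=\lim_N\tau(x\sh^N(y))=\tau(x)\tau(y)$. So $T$ is scalar-valued and $\cM$ is a factor.
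\end{proof}

Fix $n$ and $m$, and put $\gamma_t=\sigma_{n+t}\sigma_{n+t+1}\cdots\sigma_{n+t+m-1}$. The braid $g_N=\gamma_N\cdots\gamma_1\in B_{(n)}$ carries the strands $n+1,\dots,n+m$ across the next $N$ strands.

\begin{Lm}\label{limit}
If $x\in\cM_{n+m}$, then $g_Nxg_N^{-1}\to E_n(x)$ weakly. The same holds if every $\sigma_i$ in $g_N$ is replaced by $\sigma_i^{-1}$.
\end{Lm}
\begin{proof}
In both cases $g_N\sigma_{j+m}g_N^{-1}=\sigma_j$ for $n<j<n+N$. Hence $g_Nxg_N^{-1}$ commutes with these $\sigma_j$, and every weak cluster point lies in $\cM_n$. Since $g_N$ commutes with $\cM_n$, we also have $E_n(g_Nxg_N^{-1})=E_n(x)$.
\end{proof}

\begin{Def}
The \emph{asymptotic operators} of $\varphi$ are $\cO_n=E_n(\sigma_n)$. We say that $\varphi$ has \emph{finite statistics} if $\ker\cO_1=0$.
\end{Def}

Lemma \ref{limit} with $m=1$ shows that $\cO_n\in B_{(n-1)}''$. With $v_n=\sigma_{n-1}\cdots\sigma_1\in B_n$, it also gives the weak limit
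\begin{equation}\label{O}
\cO_1=\lim_n\sigma_n\cdots\sigma_2\,\sigma_1\,\sigma_2^{-1}\cdots\sigma_n^{-1}=\lim_nv_n^{-1}\sigma_nv_n .
\end{equation}

\paragraph{1.5. The main result.}
Every positive Markov trace is an average of indecomposable ones with the same parameter (Lemma \ref{markov}). So it suffices to describe those.

\begin{Th}\label{main}
Let $z\ne0$. A function $\varphi$ on $B_\infty$ is an indecomposable positive Markov trace with parameter $z$ if and only if there exist a unitary modular category, simple objects $Y_1,\dots,Y_r$ in it (repetitions allowed), and an $r\times r$ phase matrix $q$ such that
\[
\sum_jd_{Y_j}=\frac1{|z|},\qquad q_{jj}\,\theta_{Y_j}=\frac z{|z|}\quad(1\le j\le r),
\]
and
\[
\varphi(b)=|z|^n\sum_{k:\;bk=k}q(b,k)\,\langle b,k\rangle_Y\qquad(b\in B_n).
\]
\end{Th}

Let $\mathsf D$ be the set of dimensions of nonzero objects of unitary modular categories. Its elements are cyclotomic integers \cite{ENO}.

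\begin{Co}\label{values}
A positive Markov trace with parameter $z\ne0$ exists if and only if $1/|z|\in\mathsf D$. Every nonzero object of every unitary braided category has its dimension in $\mathsf D$. The set $\mathsf D$ is closed and countable, hence nowhere dense in $\mathbb R$.
\end{Co}

The next theorem is the analogue of Thoma's theorem \cite{T} and of the main theorem of \cite{DN}.

\begin{Th}\label{chars}
Let $\varphi$ be an indecomposable character of $B_\infty$.
\begin{itemize}
\item[(a)] The operator $\cO_1$ is normal. Its distribution $\mu$ with respect to $\tau$ is atomic on $\mathbb C\setminus\{0\}$, and $\mu(\{z\})/|z|\in\mathsf D$ for every atom $z\ne0$.
\item[(b)] The character $\varphi$ has finite statistics if and only if there exist an at most countable family of nonzero objects $X_i$ of a unitary braided category and numbers $\alpha_i>0$ with $\sum_i\alpha_id_{X_i}=1$ such that
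\begin{equation}\label{thoma}
\varphi(b)=\sum_{k:\;bk=k}\alpha_k\,\langle b,k\rangle_X\qquad(b\in B_n).
\end{equation}
\item[(c)] If $\cO_1$ is invertible, then there exist simple objects $Y_1,\dots,Y_r$ of a unitary modular category, a phase matrix $q$, and numbers $\alpha_j>0$ with $\sum_j\alpha_jd_{Y_j}=1$ such that
\begin{equation}\label{modform}
\varphi(b)=\sum_{k:\;bk=k}\alpha_k\,q(b,k)\,\langle b,k\rangle_Y\qquad(b\in B_n).
\end{equation}
\end{itemize}
\end{Th}

A unitary solution $R\in\End(V\otimes V)$ of the Yang--Baxter equation, with $\dim V<\infty$, defines representations of $B_n$ on $V^{\otimes n}$. Their normalized traces form a character $\varphi_R$. These characters were classified for $R^2=1$ in \cite{LPW} and studied in general in \cite{CL}.

\begin{Co}\label{Rmat}
For every such $R$, the partial trace of $R$ is invertible and $\varphi_R$ has the form \eqref{modform}.
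\end{Co}

All of this rests on the following theorem. The crossed product $\cC\rtimes\cS$ is recalled in Theorem \ref{crossed}.

\begin{Th}\label{finite}
Let $\cC$ be a unitary braided category generated by nonzero objects $X_1,\dots,X_s$ and their conjugates. Let $\cS$ be its subcategory of transparent objects with trivial twist.
\begin{itemize}
\item[(a)] The category $\cC\rtimes\cS$ has only finitely many simple objects up to tensoring with invertible objects.
\item[(b)] There exist simple objects $Y_1,\dots,Y_r$ of a unitary modular category, a phase matrix $q$, and a map $\kappa:\{1,\dots,r\}\to\{1,\dots,s\}$ such that, whenever $bk=k$,
\[
\langle b,k\rangle_X=\sum_{l:\;bl=l,\ \kappa(l)=k}q(b,l)\,\langle b,l\rangle_Y .
\]
In particular $d_{X_i}=\sum_{\kappa(j)=i}d_{Y_j}$.
\end{itemize}
\end{Th}

\section{Realizations of the characters}

\paragraph{2.1. A construction.}
Let $X_i$ and $\alpha_i$ be as in Theorem \ref{chars}(b). Let $\cN_n$ be the $C^*$-algebra of bounded matrices $(x_{kl})_{k,l\in I^n}$ with $x_{kl}\in\Hom(X_l,X_k)$, where $x_{kl}=0$ unless $k$ is a permutation of $l$. Put
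\[
\tau(x)=\sum_k\alpha_k\Tr(x_{kk}).
\]
This is a tracial state, since $\alpha_k$ is invariant under permutations of $k$. It is compatible with the embeddings $x\mapsto x\otimes1$, since $\sum\alpha_id_{X_i}=1$. The braiding gives unitary representations $B_n\to\cN_n$, and $\tau(b)$ is the right side of \eqref{thoma}.

\begin{Prop}\label{real}
Formula \eqref{thoma} defines an indecomposable character with finite statistics. The eigenvalues of its operator $\cO_1$ are the eigenvalues of the operators $\alpha_i\theta_{X_i}$.
\end{Prop}
\begin{proof}
The character satisfies Proposition \ref{mult}(c), so it is indecomposable. Let $D_j\in\cN_n$ act on $X_k$ as $\alpha_{k_j}\theta_{X_{k_j}}$ in the $j$-th factor. By naturality, $v_n^{-1}D_nv_n=D_1$. Taking the partial trace over the last strand gives $\tau(x\sigma_n)=\tau(xD_n)$ for $x\in\cN_n$. Hence $\tau(xv_n^{-1}\sigma_nv_n)=\tau(xD_1)$ for $x\in\cN_n$. By \eqref{O}, $\cO_1=D_1$ in the weak closure of $\bigcup\cN_n$.
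\end{proof}

\paragraph{2.2. The phases.}
Given an $r\times r$ phase matrix $q$, let $\mathrm{Hilb}^q$ be the category of finite-dimensional $\mathbb Z^r$-graded Hilbert spaces, braided by the bicharacter $(u,v)\mapsto\prod q_{ij}^{u_iv_j}$. Let $e_j$ denote the $j$-th basis vector of $\mathbb Z^r$ and also the line of that degree. For objects $Y_j$ of a unitary braided category $\cC$, the objects $\widetilde Y_j=Y_j\boxtimes e_j$ of $\cC\boxtimes\mathrm{Hilb}^q$ satisfy
\begin{equation}\label{phase}
\langle b,k\rangle_{\widetilde Y}=q(b,k)\,\langle b,k\rangle_Y,\qquad\theta_{\widetilde Y_j}=q_{jj}\theta_{Y_j}.
\end{equation}
So \eqref{modform} is a special case of \eqref{thoma}. It always defines an indecomposable character, and the eigenvalues of $\cO_1$ are the numbers $\alpha_jq_{jj}\theta_{Y_j}$.

\section{Examples}

\paragraph{3.1. The trivial modular category.}
Take $Y_j=\one$, $q_{jj}=\pm1$, and $q_{ij}=1$ for $i\ne j$. Then \eqref{modform} gives the characters of $\mathfrak S_\infty$ with finitely many Thoma parameters of sum one. Now take $r=2$, $\alpha_1=\alpha_2=1/2$, $q_{11}=q_{22}=1$ and $q_{12}=e^{it}$. This gives a Markov trace with $z=1/2$ and $\varphi(\sigma_1^2)=(1+e^{2it})/2$. The last number is usually transcendental, so the phases cannot be omitted from Theorem \ref{main}.

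\paragraph{3.2. The role of the hypotheses.}
Let $H$ be any normal subgroup of $B_\infty$ consisting of pure braids. Its indicator function is a positive Markov trace with $z=0$, and our results do not describe these traces. In Theorem \ref{finite} the braiding must be unitary: the $C^*$-tensor categories $\operatorname{Rep}SU_t(2)$, $0<t<1$, have non-unitary braidings and objects of every dimension greater than $2$. Finite generation is also needed, as an infinite product of Fibonacci categories shows.

\section{The asymptotic operators and the category of tangles}

The first lemma corresponds to the commutation lemma of \cite{DN}. We write $b(n)$ for the action of a braid on $\mathbb N$ through its permutation.

\begin{Lm}\label{cov}
For every character, the operators $\cO_n$ are normal and commute with each other. Moreover $b\,\cO_n\,b^{-1}=\cO_{b(n)}$ for all $b\in B_\infty$.
\end{Lm}
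\begin{proof}
If $i>n$, then $\sigma_i$ commutes with $\cO_n\in\cM_n$. If $i<n-1$, then $\sigma_i$ lies in $\cM_n$ and commutes with $\sigma_n$, so it commutes with $\cO_n$. For $\epsilon=\pm1$ we have
\[
\sigma_n^{\epsilon}\,\cO_{n+1}\,\sigma_n^{-\epsilon}=E_{n+1}(\sigma_n^{\epsilon}\sigma_{n+1}\sigma_n^{-\epsilon})=E_{n+1}(\sigma_{n+1}^{-\epsilon}\sigma_n\sigma_{n+1}^{\epsilon}).
\]
By Lemma \ref{limit}, the last term is the weak limit of $\sigma_N^{-\epsilon}\cdots\sigma_{n+1}^{-\epsilon}\,\sigma_n\,\sigma_{n+1}^{\epsilon}\cdots\sigma_N^{\epsilon}$. By the same lemma, this limit is $\cO_n$. This proves the last assertion.

For $m>n$, the operator $\cO_m\in B_{(n)}''$ commutes with $\cM_n$, hence with $\cO_n$ and $\cO_n^*$. In particular $\cO_2^*$ commutes with $\cM_1$, so $E_1(\cO_2^*\sigma_1)=E_1(\sigma_1\cO_2^*)$. Therefore
\[
\cO_1\cO_1^*=E_1(\sigma_1\cO_1^*)=E_1(\cO_2^*\sigma_1)=E_1(\sigma_1\cO_2^*)=E_1(\cO_1^*\sigma_1)=\cO_1^*\cO_1.\qedhere
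\]
\end{proof}

\begin{Lm}\label{markov}
A character is a Markov trace with parameter $z$ if and only if $\cO_1=z$. These traces form a closed face of the set of characters. Hence each of them is an average of indecomposable ones.
\end{Lm}
\begin{proof}
If $\varphi$ is a Markov trace, then $\tau(xv_n^{-1}\sigma_nv_n)=z\tau(x)$ for $x\in B_n$, so $\cO_1=z$ by \eqref{O}. Conversely, let $\cO_1=z$. Then all $\cO_n=z$, and $\tau(x\sigma_n)=z\tau(x)$ for all $x\in\cM_n$. A character dominated by a multiple of $\varphi$ has the form $\tau(h\,\cdot)$ with $h$ central. Since $h\in\cM_n$ for all $n$, such a character is a Markov trace with parameter $z$. This includes $\varphi$ itself. Closedness is clear, and the last claim is Choquet's theorem.
\end{proof}

For the rest of this section $\varphi$ is indecomposable. Let $p_n(\Delta)$ be the spectral projection of $\cO_n$ for a Borel set $\Delta$, so that $\mu(\Delta)=\tau(p_n(\Delta))$. Suppose $x\in\cM_n$ and $p_n(\Delta)x=x$. Since $p_{n+1}(\Delta)\sigma_n^{\pm1}=\sigma_n^{\pm1}p_n(\Delta)$, we obtain
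\begin{equation}\label{destab}
\tau\bigl(x\,p_{n+1}(\Delta)\,\sigma_n\bigr)=\tau(x\,\cO_n),\qquad
\tau\bigl(x\,p_{n+1}(\Delta)\,\sigma_n^{-1}\bigr)=\tau(x\,\cO_n^*).
\end{equation}
The next argument is Okounkov's \cite{Ok}, as used in \cite{DN}.

\begin{Lm}\label{atomic}
The measure $\mu$ is atomic on $\mathbb C\setminus\{0\}$. If $\cO_1$ is invertible, then $\mu$ has finite support.
\end{Lm}
\begin{proof}
By \eqref{destab} and Proposition \ref{mult},
\[
\Bigl|\int_\Delta\zeta\,d\mu(\zeta)\Bigr|=\bigl|\tau(p_1(\Delta)p_2(\Delta)\sigma_1)\bigr|\le\tau(p_1(\Delta)p_2(\Delta))=\mu(\Delta)^2 .
\]
Let $\Delta$ lie in the disc of radius $|z|/2$ about a point $z\ne0$. The left side is then at least $|z|\mu(\Delta)/2$, so either $\mu(\Delta)=0$ or $\mu(\Delta)\ge|z|/2$. Thus $\mu$ has finite support in each such disc.
\end{proof}

Let $z_i$, $i\in I$, be the nonzero atoms. Put
\[
\alpha_i=|z_i|,\qquad\theta_i=z_i/|z_i|,\qquad p^k=p_1(\{z_{k_1}\})\cdots p_n(\{z_{k_n}\})\quad(k\in I^n).
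\]
For $b\in B_n$ we have $bp^kb^{-1}=p^{bk}$, so $\tau(bp^k)=0$ unless $bk=k$. When $bk=k$, define
\[
\langle b,k\rangle=\alpha_k^{-1}\,\tau(bp^k).
\]
This number is invariant under conjugation of the coloured braid. By \eqref{destab},
\[
\bigl\langle b\sigma_n^{\pm1},(k,k_n)\bigr\rangle=\theta_{k_n}^{\pm1}\,\langle b,k\rangle .
\]
The theorems of Alexander and Markov \cite{KT} apply equally to links with coloured components. So $\langle b,k\rangle$ is the value, on the closure of $(b,k)$, of an invariant $\langle L\rangle$ of framed oriented $I$-coloured links. A positive twist of a component of colour $i$ multiplies this invariant by $\theta_i$. By Proposition \ref{mult} it is multiplicative under split unions. We put $\langle\emptyset\rangle=1$.

Let $\mathcal T$ be the category whose morphisms are linear combinations of framed oriented $I$-coloured tangles. For a tangle $T$, let $T^*$ be its reflection in a horizontal plane with all orientations reversed, and extend $*$ antilinearly. On braids this is inversion. For an endomorphism $T$, let $\Tr(T)$ be the invariant of its closure. The next lemma uses Olshanski's way of multiplying double cosets.

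\begin{Lm}\label{pos}
$\Tr(T^*T)\ge0$ for every morphism $T$ of $\mathcal T$.
\end{Lm}
\begin{proof}
Bending endpoints and composing with braids preserve the form $\Tr(T'^*T)$. A tangle has equally many incoming and outgoing ends of each colour. So we may work in $\End(k)$, where $k\in I^n$ and all ends point upwards.

Up to framing, every tangle $T$ in $\End(k)$ is obtained by closing the last $m$ strands of a braid $b\in B_{n+m}$ with a colouring $(k,l)$. This is Alexander's theorem again: apply his moves to the closure of $T$, keeping the $n$ closing arcs fixed and running the new arcs close to the axis. Changes of framing only contribute scalars, so we may ignore them. Choose such a presentation for each $T$, and put
\[
x=b\,p^{(k,l)}\in\cM_{n+m},\qquad\Psi(T)=\alpha_l^{-1}E_n(x).
\]
Let $T'$ be a second tangle, with data $b',m',l',x'$. For $N\ge m'$ we have $g_N\in B_{(n+m')}\,g_{m'}$, and $B_{(n+m')}$ commutes with $x'$. Put $g=g_{m'}$. Lemma \ref{limit} gives
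\[
\tau\bigl(E_n(x')^*E_n(x)\bigr)=\lim_N\tau(x'^*g_Nxg_N^{-1})=\tau(x'^*gxg^{-1})=\tau\bigl(b'^{-1}gbg^{-1}\,p^{(k,l',l)}\bigr).
\]
In $gbg^{-1}$, the strands coloured by $l'$ lie entirely on one side of all the others. Closing the last $m$ strands of this braid therefore gives $T\otimes1_{l'}$. So the closure of $b'^{-1}gbg^{-1}$ is the closure of $T'^*T$, and
\[
\Tr(T'^*T)=\alpha_k^{-1}\,\tau\bigl(\Psi(T')^*\Psi(T)\bigr).
\]
The right side is a positive definite kernel in $T'$ and $T$.
\end{proof}

\begin{Prop}\label{cat}
There is a unitary braided category with objects $X_i$, $i\in I$, such that $\langle b,k\rangle_X=\langle b,k\rangle$ whenever $bk=k$. In particular $d_{X_i}=\mu(\{z_i\})/|z_i|$.
\end{Prop}
\begin{proof}
The morphisms $T$ with $\Tr(T'T)=0$ for all $T'$ form a tensor ideal. By Lemma \ref{pos}, they are exactly the morphisms with $\Tr(T^*T)=0$, and this set is closed under $*$. Pass to the quotient. There $\Tr$ is positive definite, and $\End(\one)=\mathbb C$ by multiplicativity.

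Let $x_1,\dots,x_N\in\Hom(\one,W)$ be orthonormal. Then $e=\sum x_jx_j^*$ is a self-adjoint idempotent, and
\[
0\le\Tr\bigl((1-e)^*(1-e)\bigr)=\Tr(1_W)-N .
\]
So $\Hom(\one,W)$ is finite-dimensional, and by bending so is every morphism space. A finite-dimensional $*$-algebra with a positive definite trace is a $C^*$-algebra. After adjoining direct sums and subobjects, we thus obtain a $C^*$-tensor category.

The crossings form a unitary braiding. The cups and caps solve the conjugate equations. These solutions are standard, because the left and right closures of a tangle are isotopic. Hence $\Tr$ is the canonical trace. Let $X_i$ be a single upward point of colour $i$.
\end{proof}

\section{A proof of the main result}

We first prove Theorem \ref{finite}, in a sequence of lemmas. We need the crossed product construction, which is due to M\"uger \cite{M1} and builds on \cite{DR}.

\begin{Th}[\cite{DR,M1}]\label{crossed}
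Let $\cS$ be a full subcategory of a unitary braided category $\cC$, closed under tensor products, conjugates, direct sums and subobjects. Suppose its objects are transparent and have trivial twist. Then $\cS\simeq\operatorname{Rep}G$ for a compact group $G$. There exist a unitary braided category $\cC\rtimes\cS$ and a faithful braided tensor $*$-functor $F:\cC\to\cC\rtimes\cS$ with the following properties:
\begin{itemize}
\item[(a)] every object of $\cC\rtimes\cS$ is a subobject of some $F(V)$;
\item[(b)] $F(V)$ is a multiple of $\one$ for $V\in\cS$;
\item[(c)] $G$ acts continuously on $\cC\rtimes\cS$ by braided automorphisms that fix the image of $F$, and $\End(F(V))^G=F(\End(V))$.
\end{itemize}
\end{Th}

The functor $F$ preserves traces and twists. Indeed, for simple $V$ the algebra $\End(F(V))$ has only one $G$-invariant state, by (c). So the left and right traces given by the image of a standard solution agree.

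Now let $\cC$ and $\cS$ be as in Theorem \ref{finite}, and put $\cD=\cC\rtimes\cS$.

\begin{Lm}\label{centre}
Up to isomorphism, $\cD$ has at most one transparent simple object other than $\one$. If $Y$ is simple and $W$ is a transparent simple subobject of $Y\bar Y$, then $W\cong\one$.
\end{Lm}
\begin{proof}
Let $W\subset F(V)$ be transparent and simple, with $V$ simple. The projection onto the transparent part of $F(V)$ is $G$-invariant, so it equals $1$. Hence $V$ is transparent. If $\theta_W=1$, then $V\in\cS$ and $W\cong\one$.

If $W$ and $W'$ are transparent simple objects of twist $-1$, then $W\bar W'$ is transparent with trivial twist. It is therefore a multiple of $\one$, so $W\cong W'$ and $W$ is invertible. If such a $W$ were contained in $Y\bar Y$, we would have $WY\cong Y$. This contradicts $\theta_{WY}=-\theta_Y$.
\end{proof}

Decompose the objects $F(X_i)$ into simple summands, and list all of these, with repetitions, as $A_1,\dots,A_a$. Put
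\[
X=\one\oplus\bigoplus_j(A_j\oplus\bar A_j),\qquad d=d_X .
\]
Then $X\cong\bar X$, and every simple object of $\cD$ occurs in some power $X^n$. Let $\Irr$ be the set of isomorphism classes of simple objects of $\cD$. For $Y,Z\in\Irr$ define
\[
N_n(Y)=\dim\Hom(Y,X^n),\qquad\nu_n(Y)=\frac{N_n(Y)\,d_Y}{d^n},\qquad\Gamma_{YZ}=\dim\Hom(Z,YX).
\]
The matrix $\Gamma$ is symmetric. The probability measure $\nu_n$ is the law at time $n$ of the Markov chain that starts at $\one$ and has transition probabilities $\Gamma_{YZ}\,d_Z/(d\,d_Y)$.

\begin{Lm}\label{amen}
$\nu_{2n}(\one)^{1/2n}\to1$.
\end{Lm}
\begin{proof}
The matrix $\Gamma$ is nonnegative, symmetric and irreducible, so $N_{2n}(\one)^{1/2n}$ tends to its norm on $\ell^2(\Irr)$. This norm is at most $d$, by the Schur test. We show that it equals $d$.

Work in $\End(X^n\bar X)$, with $B_n$ acting on the first $n$ factors. Let $\rho:\one\to X\bar X$ come from a standard solution, and let $e=d^{-1}\,1_{X^{n-1}}\otimes\rho\rho^*$. This projection commutes with $B_{n-1}$ and has trace $d^{-2}$. Also $e\sigma_{n-1}e=d^{-1}\theta e$, where $\theta$ is the twist of the $(n-1)$-st factor. Put $f_i=u_ieu_i^{-1}$. For $j<i$, formula \eqref{coset} gives
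\[
\tr(f_if_j)=\|e\,u_i^{-1}u_j\,e\|_2^2=\|e\sigma_{n-1}e\|_2^2=d^{-4}.
\]
Hence
\begin{equation}\label{lln}
\Bigl\|\frac{d^2}n\sum_{i=1}^nf_i-1\Bigr\|_2^2\le\frac{d^2}n .
\end{equation}

Let $Q_Y$ be the isotypic projections of $X^n$, and $Q'_Z$ those of $X^n\bar X$. They commute with each other and with $B_n$. Let $E$ be the conditional expectation onto the algebra they generate, and put $h=d^2E(e)$. Since $E(f_i)=E(e)$, the bound \eqref{lln} gives $\|h-1\|_2\le d/\sqrt n$. Therefore $\tr\sqrt h\ge1-d/\sqrt n$.

We now compute $\tr\sqrt h$. By naturality, $Q'_Ze=Q''_Ze$, where $Q_Z''$ is the isotypic projection of $X^{n-1}$. Moreover $\tr(xe)=d^{-2}\tr(x)$ for $x\in\End(X^n)$. It follows that
\[
\tr(Q_YQ'_Z)=\frac{N_n(Y)\,\Gamma_{YZ}\,d_Z}{d^{n+1}},\qquad
\tr(Q_YQ'_Zh)=\frac{N_{n-1}(Z)\,\Gamma_{YZ}\,d_Y}{d^{n}} .
\]
The number $\tr\sqrt h$ is the sum over $Y,Z$ of the geometric means of these two quantities. So
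\[
\tr\sqrt h=\frac1d\sum_{Y,Z}\Gamma_{YZ}\sqrt{\nu_n(Y)\,\nu_{n-1}(Z)}\le\frac{\|\Gamma\|}d .
\]
Letting $n\to\infty$ gives $\|\Gamma\|\ge d$.
\end{proof}

For simple $Y$ put
\[
t(Y)=\tr(m_{X,Y})=\frac{S(X,Y)}{d\,d_Y}.
\]
This number is real and $t(\bar Y)=t(Y)$. Since $X$ contains $\one$, we have $-1+2/d\le t(Y)\le1$. The next lemma is modelled on Jordan's argument that elements of a finite linear group which are close to the identity commute.

\begin{Lm}\label{gap}
There is $\varepsilon>0$ such that every simple $Y$ with $t(Y)>1-\varepsilon$ is invertible.
\end{Lm}
\begin{proof}
Since $X$ generates $\cD$, an object $W$ is transparent exactly when $m_{X,W}=1$. The object $\bar XX$ has finitely many simple constituents. So there is $\eta>0$ with $\|m_{X,W}-1\|>\eta$ for all its non-transparent constituents $W$. Put $\varepsilon=\eta^2/(8d^2)$, and let $t(Y)>1-\varepsilon$.

If $Z\subset XY$ is simple, then $Y\subset\bar XZ$, so $d_Z\ge d_Y/d$. Hence every nonzero projection in $\End(XY)$ has normalized trace at least $d^{-2}$. This bound does not depend on $Y$, and it gives
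\[
\|m_{X,Y}-1\|^2\le d^2\,\|m_{X,Y}-1\|_2^2=2d^2(1-t(Y))<\eta^2/4 .
\]
The same estimate holds for $\bar Y$. By \eqref{balance}, $\|m_{X,Y\bar Y}-1\|<\eta$. By naturality, $\|m_{X,W}-1\|<\eta$ for every $W\subset Y\bar Y$.

Thus every common simple constituent of $\bar XX$ and $Y\bar Y$ is transparent. By Lemma \ref{centre} it is $\one$. For each simple $A\subset X$ we get
\[
\dim\End(AY)=\dim\Hom(\bar AA,Y\bar Y)=1 .
\]
So $m_{A,Y}$ is a scalar $\lambda$ of modulus one. The unitary $m_{A,\bar Y}$ has normalized trace $\bar\lambda$, so it equals $\bar\lambda$. By \eqref{balance}, $m_{A,Y\bar Y}=1$. Therefore $Y\bar Y$ is transparent. Lemma \ref{centre} now shows that $Y\bar Y$ is a multiple of $\one$, and so $Y\bar Y\cong\one$.
\end{proof}

Let $P\subset\Irr$ be the abelian group of invertible objects. It acts on $\Irr$ by tensoring.

\begin{Lm}\label{orbits}
The set $\Irr/P$ is finite. For every nonzero object $A$, some power $A^N$ with $N\ge1$ contains an invertible object.
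\end{Lm}
\begin{proof}
For simple $Y$ we have $t(Y)^k=S(X^k,Y)/(d^kd_Y)$. The symmetry of $S$ therefore gives
\[
\sum_Y\nu_n(Y)\,t(Y)^k=\frac{S(X^k,X^n)}{d^{k+n}}=\sum_W\nu_k(W)\,t(W)^n .
\]
For even $n$, the right side is at least $\nu_k(\one)$. Take $\varepsilon$ as in Lemma \ref{gap}, with $\varepsilon<1/d$. Then $|t(Y)|\le1-\varepsilon$ for $Y\notin P$. Hence, for all even $n$ and $k$,
\begin{equation}\label{return}
\nu_n(P)\ge\nu_k(\one)-(1-\varepsilon)^k .
\end{equation}
By Lemma \ref{amen}, we can fix an even $k$ for which the right side is positive.

Let $P_Y$ be the stabilizer of $Y$ in $P$. Its elements are distinct constituents of $Y\bar Y$, so
\[
w(Y):=d_Y^2/|P_Y|\ge1 .
\]
Tensoring with a nonzero object $A$ defines a Markov chain on $\Irr/P$, with transition probabilities
\[
\pi_A(Y,Z)=\frac{d_Z}{d_A\,d_Y\,|P_Z|}\sum_{g\in P}\dim\Hom(gZ,YA).
\]
Frobenius reciprocity gives $w(Y)\pi_A(Y,Z)=w(Z)\pi_{\bar A}(Z,Y)$. So $w$ is an invariant measure for every $\pi_A$.

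The chain $\pi_X$ is irreducible, and its $n$-step return probability at the orbit of $\one$ is $\nu_n(P)$. By \eqref{return}, this does not tend to zero, so the chain is positive recurrent. Its invariant measure $w$ therefore has finite total mass. As $w\ge1$, the set $\Irr/P$ is finite.

Finally, a finite Markov chain with a strictly positive invariant measure has no transient states. So $\pi_A$ returns to the orbit of $\one$, which is the second assertion.
\end{proof}

Choose $N\ge1$ such that each $A_j^N$ contains an invertible object $g_j$. For $g\in P$ and simple $Y$, the monodromy of $g$ with $Y$ is a scalar $m(g,Y)$. It is multiplicative in $g$, and $m(g,Z)=m(g,Y)m(g,Y')$ whenever $Z\subset YY'$. In particular
\begin{equation}\label{root}
m(g,A_j)^N=m(g,g_j).
\end{equation}
Let $\cD_0$ be the subcategory of objects that have trivial monodromy with every $g\in P$. It is closed under tensor products and subobjects, and it contains every $A_j\bar A_j$.

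\begin{Lm}\label{zero}
The category $\cD_0$ has finitely many simple objects.
\end{Lm}
\begin{proof}
Let $P_0=P\cap\cD_0$. By \eqref{root}, the map $g\mapsto(m(g,A_j))_j$ is a homomorphism from $P_0$ to a finite group of tuples of $N$-th roots of unity. Its kernel consists of transparent objects, so it has order at most two by Lemma \ref{centre}. Thus $P_0$ is finite. If a simple $Y$ and $gY$ both lie in $\cD_0$, then $g\in P_0$. So each of the finitely many $P$-orbits contains only finitely many simple objects of $\cD_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{finite}]
Part (a) is Lemma \ref{orbits}. For (b), note that $m(g_i,g_j)$ is symmetric in $i$ and $j$. So we can choose an $a\times a$ phase matrix $\beta$ with
\[
\beta_{ij}^{2N^2}=m(g_i,g_j)^{-1}.
\]
Let $\widetilde\cD\subset\cD\boxtimes\mathrm{Hilb}^\beta$ be generated by the objects $\widetilde A_j=A_j\boxtimes e_j$ and their conjugates. Its simple objects are pairs $(Y,v)$ with $Y\in\Irr$ and $v\in\mathbb Z^a$.

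Suppose $(Y,v)$ and $(Y',v)$ are simple objects of $\widetilde\cD$. Then $Y'\bar Y$ is contained in a product of objects $A_j\bar A_j$, so it lies in $\cD_0$. Thus $Y'\subset WY$ for some simple $W\in\cD_0$. By Lemma \ref{zero}, $\widetilde\cD$ has finitely many simple objects of each degree $v$.

The invertible object $(g_i^N,N^2e_i)$ belongs to $\widetilde\cD$. By \eqref{root}, its monodromy with $\widetilde A_j$ is $m(g_i,g_j)\beta_{ij}^{2N^2}=1$. So it is transparent, and its square $h_i$ is transparent with trivial twist. Let $\cS'$ be the subcategory generated by the $h_i$ and their inverses, and let $F':\widetilde\cD\to\widetilde\cD\rtimes\cS'$ be the functor of Theorem \ref{crossed}.

We have $F'(h_i)\cong\one$, and $h_i$ has degree $2N^2e_i$. Hence every simple object of $\widetilde\cD\rtimes\cS'$ occurs in some $F'(Y,v)$ with $0\le v_j<2N^2$ for all $j$. So this category has finitely many simple objects. It embeds, as a unitary braided category, in its Drinfeld centre, which is a unitary modular category \cite{M2}.

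Let $Y_1,\dots,Y_r$ be all the simple summands of the objects $F'(\widetilde A_j)$, with repetitions. Put $\kappa(u)=i$ if $Y_u$ comes from $X_i$. Put $q_{uu'}=\beta_{jj'}^{-1}$ if $Y_u$ comes from $A_j$ and $Y_{u'}$ from $A_{j'}$. The functors $F$ and $F'$ preserve braidings and traces. When the colours are decomposed into direct sums, $\langle b,k\rangle$ becomes the sum over the $b$-invariant choices of summands. Together with \eqref{phase}, this gives the formula in (b). The statement on dimensions is the case $n=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{chars}]
Part (a) follows from Lemmas \ref{cov} and \ref{atomic}, Proposition \ref{cat}, and Theorem \ref{finite} applied to the category generated by a single $X_i$.

Suppose $\ker\cO_1=0$. Then $\sum_kp^k=1$, so $\varphi(b)=\sum_k\tau(bp^k)$. By Proposition \ref{cat}, this is \eqref{thoma}, and $\sum\alpha_id_{X_i}=\sum\mu(\{z_i\})=1$. The converse is Proposition \ref{real}. This proves (b).

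If $\cO_1$ is invertible, then $I$ is finite by Lemma \ref{atomic}. Substituting Theorem \ref{finite}(b) into \eqref{thoma} gives \eqref{modform}, where $Y_j$ has the weight $\alpha_{\kappa(j)}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By Lemma \ref{markov}, we must describe the indecomposable characters with $\cO_1=z$. By Theorem \ref{chars}(c), each of them has the form \eqref{modform}. By subsection 2.2, formula \eqref{modform} always gives an indecomposable character, and $\cO_1=z$ holds exactly when $\alpha_j=|z|$ and $q_{jj}\theta_{Y_j}=z/|z|$ for all $j$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{values}]
If a positive Markov trace with parameter $z\ne0$ exists, then $1/|z|\in\mathsf D$ by Lemma \ref{markov} and Theorem \ref{main}. Conversely, if $1/|z|=\sum d_{Y_j}$, then we can choose the $q_{jj}$ as Theorem \ref{main} requires. The second assertion follows from Theorem \ref{finite}(b). The set of characters is compact under pointwise convergence, so the set of Markov parameters is compact. Hence $\mathsf D$ is closed. It is countable because it consists of algebraic numbers.
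\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{Rmat}]
By Proposition \ref{mult}, $\varphi_R$ is indecomposable. We realize $\cM$ inside the tracial infinite tensor product of copies of $\End(V)$, where the tensor shift extends $\sh$.

We first recall why $\cO_1$ is the partial trace of $R$ (compare \cite{CL}). Let $F_n$ be the conditional expectation onto the first $n$ tensor factors. By Lemma \ref{limit}, $\cO_n=\sh^{n-1}(\cO_1)$. By Lemma \ref{cov}, $\cO_n=v_n\cO_1v_n^{-1}$. Hence
\[
\|F_n(\cO_1)\|_2=\|F_n(\cO_n)\|_2=\|F_1(\cO_1)\|_2 .
\]
Letting $n\to\infty$ gives $\cO_1=F_1(\cO_1)$. By \eqref{O}, $F_1(\cO_1)=F_1(R)$, which is the normalized partial trace.

It remains to show that $\mu(\{0\})=0$. We count permutation braids, as Etingof and Penneys do in \cite{EP}. Put $\Pi_1=\{1\}$ and $\Pi_n=\{u_ib:1\le i\le n,\ b\in\Pi_{n-1}\}$, a family of $n!$ braids. The projection $p=p_1(\{0\})\cdots p_n(\{0\})$ commutes with $B_n$. We claim that
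\[
\tau(p\,y^{-1}y')=\mu(\{0\})^n\,\delta_{y,y'}\qquad(y,y'\in\Pi_n).
\]
Write $y=u_ib$ and $y'=u_jb'$. If $i\ne j$, then $y^{-1}y'\in B_{n-1}\sigma_{n-1}^{\pm1}B_{n-1}$ by \eqref{coset}, and the trace vanishes by \eqref{destab}. If $i=j$, the claim follows from Proposition \ref{mult} and induction on $n$.

If $\mu(\{0\})>0$, the braids in $\Pi_n$ are therefore linearly independent in $\End(V^{\otimes n})$. This gives $n!\le(\dim V)^{2n}$ for all $n$, which is false. So the matrix $\cO_1$ is invertible, and Theorem \ref{chars}(c) applies.
\end{proof}

\end{document}
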